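\documentclass[12pt, leqno]{article}

\usepackage[a4paper, margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title{Uniqueness without growth conditions for the Lagrangian Mean Curvature Flow}
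\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sobnack's interior estimate for the Graphical Curve Shortening Flow rests on the fact that the area under a graph changes at a rate given by an angle, which is bounded however the graph behaves.
We carry this idea over to the Lagrangian Mean Curvature Flow in $\Cn$, where solutions need not be graphs and the angle need not be bounded.
We prove that a flow which is carried by symplectomorphisms of $\Cn$ is determined by its initial datum, provided that this is the image under an \emph{arbitrary} symplectomorphism of a plane, or of any exact zero-Maslov Lagrangian with conical ends.
No bound on curvature, volume or angle is assumed.
In the same generality, we show that bounds on the Lagrangian angle are preserved and that a Harnack inequality holds.
\end{abstract}

\section{Introduction}\label{SEC:intro}

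The \emph{Mean Curvature Flow (MCF)} moves a submanifold of Euclidean space with velocity equal to its mean curvature vector.
A closed submanifold has exactly one evolution for a short time.
In the non-compact case, Ecker \& Huisken (\cite{EH}) found that an entire graphical hyper-surface can be evolved however fast it grows.
It is a long-standing problem to decide when \emph{uniqueness} is equally insensitive to the behaviour of solutions at infinity.
Tychonoff's example shows that for the heat equation it is not.

Some qualitative restriction is unavoidable, since part of a solution may arrive from infinity at the initial time; see \cite{Pea, BR, BBF}.
Peachey excluded this by asking that the solution be proper as a map on space-time, and recorded in \cite{Pea} the conjecture that such \emph{uniformly proper} flows of plane curves are unique.
Curves which are graphs, or have graphical ends, had been treated by Barles, Biton \& Ley (\cite{BBL}) and by Chou \& Zhu (\cite{CZ}).

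Our concern is with dimensions $n \geq 2$, where the known theorems are of two kinds.
The first kind assumes quantitative control.
Chen \& Yin (\cite{CY}) proved uniqueness among solutions of bounded curvature, and from initial data of uniformly bounded geometry, and Lee \& Ma (\cite{LM}) allowed the curvature to grow at a prescribed rate.
The second kind compares graphs with graphs.
For example, Daskalopoulos \& Saez (\cite{DS}) treated entire hyper-surfaces which are rotationally symmetric, or which satisfy a lower bound on the curvature. \\

Smoczyk showed in \cite{Smo} that closed Lagrangian submanifolds of $\Cn$ stay Lagrangian under the MCF.
A solution whose time slices are Lagrangian is called a \emph{Lagrangian Mean Curvature Flow (LMCF)}.
Non-compact solutions arise as models of singularities (\cite{Nev}), as graphs of symplectomorphisms (cf.~\cite{Wang}), and as graphs of gradients (\cite{CCY}).
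In the last case, $\graph(\nabla u) := \{x + i \nabla u(x)\}$ is an LMCF when
\begin{equation}\label{potential}
\pd_t u = \tr \tan^{-1}(\nabla^2 u).
\end{equation}
To our knowledge, the only uniqueness theorem for the LMCF in dimensions $n \geq 2$ which needs no control at infinity is that of Chen \& Pang (\cite{CP}).
Using the comparison principle of \cite{BBL}, they showed that entire solutions of \eqref{potential} are determined by their initial data.
Their theorem requires both flows to be entire gradient graphs, over the same plane, at all times.

The aim of this paper is to remove the graphical hypothesis, both from the initial datum and from the solutions, without putting any bound in its place.

\subsection{Area and angle}\label{sec:idea}

We take our starting point from Sobnack's paper \cite{Sob}, which builds on Sobnack \& Topping's \cite{ST1}.
For a graphical Curve Shortening Flow, the area $\mc A$ accumulated under the graph and the angle $\phi$ of its tangent satisfy
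\begin{equation}\label{Atphi}
\pd_t \mc A = \phi \in (0, \pi).
\end{equation}
Sobnack localises by turning the ends of a graph upwards until they are vertical.
The resulting flow is a barrier for every possible behaviour at the boundary, and yet by \eqref{Atphi} it gains area only at the rate $\pi$.
His interior estimate then follows from a bound on the Harnack quantity $\mc A - 2t\phi$.

An exact Lagrangian of zero Maslov class also has an area function $\mc A$ and an angle function $\theta$, and along an LMCF the first changes at the rate given by the second; Neves made much use of this in \cite{Nev}.
However, $\theta$ may be arbitrarily large, and two Lagrangians cannot be ordered by asking that one lie above the other.

We deal with these difficulties in two steps.
First, we replace the vertical ends by a twist: we rotate one Lagrangian through a very large angle outside a shrinking ball.
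However abrupt the twist is, it changes the angle by less than $\pi$ beyond what the shrinking of the ball pays for.
Second, we compare the two area functions only at intersection points of \emph{degree zero}, where the two angles are ordered.
That ordering, and the use of Floer cohomology to produce such points, come from Thomas \& Yau's uniqueness theorem for compact special Lagrangians (\cite{TY}; see also \cite{IJS}).
Our way of following a critical value in time goes back to Viterbo's spectral invariants (\cite{Vit}).

\subsection{Main results}\label{sec:results}

All Lagrangians in this paper are smooth, connected and properly embedded in $\Cn$.
We write $z = x + iy$ for points of $\Cn$, $B_r$ for the open ball of radius $r$ about the origin, and $J$ for multiplication by $i$.
The symplectic form is $\omega = \langle J \cdot, \cdot \rangle = -\dd\lambda$, where
\[
\lambda := \tfrac12 (y \cdot \dd x - x \cdot \dd y).
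\]
A \emph{marking} of a Lagrangian $L$ consists of an \emph{area function} $\mc A$ and an \emph{angle function} $\theta$.
These are smooth real functions on $L$ such that $\dd \mc A = \lambda|_L$, and such that the complex determinant of an orthonormal basis of $T_zL$ is $\pm e^{i\theta(z)}$.
A marking exists precisely when $L$ is exact and of zero Maslov class.

\begin{defn}[Symplectically conical]\label{defn:conical}
We call a Lagrangian \emph{conical} if it admits a marking and agrees, outside a compact set, with a cone centred at the origin.
We call it \emph{symplectically conical} if it is the image of a conical Lagrangian under a symplectomorphism of $\Cn$.
\end{defn}

Nothing is asked of the symplectomorphism at infinity.
For instance, the graph of $\nabla u$ is symplectically conical for every smooth $u : \R^n \to \R$, being the image of $\R^n$ under $z \mapsto z + i\nabla u(x)$.
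A symplectically conical Lagrangian may spiral, may come ever closer to itself, and may have curvature, volume and angle growing at any rate.

A \emph{symplectic isotopy} is a smooth family $(\varphi_t)$ of symplectomorphisms of $\Cn$ which starts from the identity.

\begin{defn}[Ambient LMCF]\label{defn:ambient}
An LMCF $(L_t)_{t \in [0,T]}$ is \emph{ambient} if $L_t = \varphi_t(L_0)$ for some symplectic isotopy $(\varphi_t)_{t \in [0,T]}$.
\end{defn}

This is a symplectic counterpart of Peachey's condition, which it implies.
It too involves no bound.
Every smooth entire solution of \eqref{potential} gives an ambient LMCF.
Our main result is

\begin{thm}[Uniqueness]\label{thm:unique}
Let $(L_t)_{t \in [0,T]}$ and $(L'_t)_{t \in [0,T]}$ be ambient LMCFs in $\Cn$ which start from the same symplectically conical Lagrangian.
Then $L_t = L'_t$ for all $t \in [0,T]$.
\end{thm}

We prove this in \S\ref{SEC:unique}.
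It contains the smooth case of Chen \& Pang's theorem, and shows moreover that a graphical solution has no non-graphical ambient competitor.
It also shows that an ambient flow from a symplectically conical Lagrangian retains every unitary symmetry of its initial datum.

The hypotheses are automatic for the flow of symplectomorphisms.
Given a symplectomorphism $\Psi$ of $\mathbb{C}^m$, its graph $\{(\bar z, \Psi(z))\} \subset \mathbb{C}^{2m}$ is the image of a Lagrangian plane under $\mathrm{id} \times \Psi$.
A smooth family of such graphs is carried by $\mathrm{id} \times \Psi_t \Psi_0^{-1}$.
Hence we obtain

\begin{cor}[Flows of symplectomorphisms]\label{cor:symp}
Let $(\Psi_t)_{t \in [0,T]}$ and $(\Psi'_t)_{t \in [0,T]}$ be smooth families of symplectomorphisms of $\mathbb{C}^m$ whose graphs move by the MCF.
If $\Psi_0 = \Psi_0'$, then $\Psi_t = \Psi_t'$ for all $t$.
\end{cor}

In particular, the MCF of area-preserving diffeomorphisms of the plane is unique with no condition at infinity. \\

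A marking of $L_0$ extends along an ambient LMCF: we continue $\theta$ by continuity, and let
\begin{equation}\label{Aevol}
\pd_t (\mc A \circ X) = \theta + \lambda(\pd_t X)
\end{equation}
for any parametrisation $X$ of the flow.
This is the analogue of \eqref{Atphi}.
Both $\theta$ and Neves' quantity $\mc A - t\theta$ solve the heat equation on $L_t$ (\cite{Nev}).
Since we have no growth bound, the usual Maximum Principle does not apply to them.
Its conclusions hold nonetheless, as we show in \S\ref{SEC:bounds}.

\begin{thm}[Angle bounds and Harnack inequality]\label{thm:bounds}
Let $(L_t)_{t \in [0,T]}$ be an ambient LMCF starting from a marked, symplectically conical Lagrangian.
Then on each $L_t$ there hold
\begin{gather}
\inf_{L_0} \theta \leq \theta \leq \sup_{L_0} \theta, \label{anglebdd}\\
\inf_{L_0} \mc A \leq \mc A - t\theta \leq \sup_{L_0} \mc A. \label{harnack}
\end{gather}
\end{thm}

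By \eqref{anglebdd}, almost calibrated initial data stay almost calibrated.
Inequality \eqref{harnack} is a higher-dimensional relative of the Harnack inequalities for curves in \cite{Sob, ST1, ST2}.

Both theorems follow from one comparison principle (Theorem \ref{thm:comparison}).
We make no claim about existence.
Nor do we treat all uniformly proper flows; \S\ref{SEC:beyond} describes what is left open.

\section{A local barrier}\label{SEC:barrier}

The purpose of this section is to build the twist which replaces the vertical ends of \cite{Sob}.
We first record how markings move.

The \emph{speed} of a smooth family of marked Lagrangians, parametrised by $X$, is the function
\begin{equation}\label{speed}
\mathfrak g := \pd_t(\mc A \circ X) - \lambda(\pd_t X).
\end{equation}
It does not depend on the parametrisation, and Cartan's formula gives $(\pd_t X)^\perp = J \nabla \mathfrak g$.
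We always give $\graph(\nabla u)$ the marking
\begin{equation}\label{graphmark}
\mc A = u - \tfrac12 x \cdot \nabla u, \qquad \theta = \tr \tan^{-1}(\nabla^2 u).
\end{equation}
The speed of a family of graphs is then $\pd_t u$.

A symplectic isotopy is the flow of $J\nabla G_t$ for a \emph{Hamiltonian} $G_t$, which is unique up to a function of $t$.
Once $G$ is chosen, we have $\varphi_t^*\lambda = \lambda + \dd P_t$, where
\[
P_t := \int_0^t \big( G_s + \lambda(J\nabla G_s) \big) \circ \varphi_s \, \dd s.
\]
We \emph{transport} a marking from $L$ to $\varphi_t(L)$ by setting $\mc A \circ \varphi_t := \mc A + P_t$ and continuing $\theta$ by continuity.
Markings are transported by $\varphi_t^{-1}$ by reversing this procedure.
Two facts follow from \eqref{speed}.
The family $\varphi_t(L)$ has speed $G_t$; and transporting every member of a family by one fixed $\varphi_{t_0}$ does not change its speed.

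The mean curvature vector of a marked Lagrangian is $J\nabla\theta$ (see e.g.~\cite{TY}).
As $L_t$ is connected, the Hamiltonian of an ambient LMCF can therefore be normalised so that
\begin{equation}\label{Gtheta}
G_t = \theta \qquad \text{on } L_t.
\end{equation}
The transported marking is then the one in \eqref{Aevol}.

Every symplectomorphism $\Phi$ of $\Cn$ is the end of a symplectic isotopy.
Indeed, translations reduce us to the case $\Phi(0) = 0$, the maps $s^{-1}\Phi(s\,\cdot\,)$ join $\Phi$ to its derivative, and the linear symplectic group is connected.

\begin{lem}[Cutting off]\label{lem:cutoff}
Let $(\varphi_t)_{t \in [0,T]}$ be a symplectic isotopy with Hamiltonian $G$, and let $R > 0$.
There are a compact set $Q \supset B_R$ and a compactly supported Hamiltonian $\wt G$, equal to $G$ on $B_R$, whose flow $\wt\varphi_t$ equals $\varphi_t$ on $Q$ and has the following property.
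If two marked Lagrangians $L$ and $\Lambda$ agree near $Q$, then $\varphi_t(L)$ and $\wt\varphi_t(\Lambda)$ agree in $B_R$ as marked Lagrangians.
\end{lem}

\begin{proof}
Put $Q := \bigcup_t \varphi_t^{-1}(\overline{B_R})$, and multiply $G$ by a cut-off function which equals one near the compact set $\bigcup_t \varphi_t(Q)$.
Trajectories which start near $Q$ are unchanged, and so is $P_t$ there.
In particular $\wt\varphi_t^{-1} = \varphi_t^{-1}$ on $B_R$, and this map takes $B_R$ into $Q$.
\end{proof}

Next we attach two invariants to an intersection point.

\begin{defn}[Gap and degree]\label{defn:gap}
Let $N$ and $N'$ be marked Lagrangians and let $z \in N \cap N'$.
The \emph{gap} at $z$ is $\mc A_N(z) - \mc A_{N'}(z)$.
Choose unitary coordinates in which $T_zN' = \R^n$ and $T_zN = \bigoplus_l e^{i\phi_l}\R$ with $\phi_l \in [0,\pi)$, and define the integer $\mu$ by
\[
\theta_N(z) - \theta_{N'}(z) = \phi_1 + \dots + \phi_n - \pi\mu.
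\]
We say that $z$ \emph{has degree $j$} if $\mu \leq j \leq \mu + \dim(T_zN \cap T_zN')$.
\end{defn}

If $N$ and $N'$ are the graphs of $\nabla u$ and $\nabla u'$, then gaps are critical values of $u - u'$, and the degree of a transverse point is its Morse index.
A tangential point has several degrees.

Transporting $N$ and $N'$ by the same isotopy changes neither gaps nor degrees.
For degrees, this is because the $\phi_l$ vary continuously while the number of vanishing ones is constant.
Having degree $j$ is a closed condition under $\mathrm{C}^1$--convergence of marked Lagrangians, since each $\phi_l$ tending to $\pi$ lowers $\mu$ by one in the limit and adds one to the dimension of the intersection.
Finally, the definition gives
\begin{align}
\theta_N(z) - \theta_{N'}(z) &\geq 0 && \text{if $z$ has degree $0$}, \label{deg0}\\
\theta_N(z) - \theta_{N'}(z) &\leq (n+1)\pi && \text{if $z$ has degree $0$ or $-1$}. \label{deg01}
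\end{align}

The next lemma takes the place of the bound $\phi < \pi$ in \eqref{Atphi}.

\begin{lem}[The cost of a twist]\label{lem:twist}
Let $K = k(\rho)$, where $\rho := |z|^2/2$ and $k$ is smooth, and let $\psi(z) = e^{ik'(\rho)}z$ be the time-one map of $K$.
Let $N$ be a marked Lagrangian and let $w \in N$.
Then
\begin{align}
\mc A_{\psi N}(\psi w) &= \mc A_N(w) + k - \rho k', \label{twistA}\\
\theta_{\psi N}(\psi w) &= \theta_N(w) + nk' + \sigma, \label{twistth}
\end{align}
where $\rho$, $k$ and $k'$ are evaluated at $w$, and $|\sigma| < \pi$.
If $k'' = 0$ at $w$, then $\sigma = 0$.
\end{lem}

\begin{proof}
The flow preserves $\rho$, and $\lambda(Jz) = -\rho$, which gives \eqref{twistA}.
The derivative at $w$ of the time-$s$ map is
\[
v \mapsto e^{isk'} \big( v + s k'' \langle w, v \rangle \, iw \big).
\]
An orthonormal basis of $T_wN$ is a unitary basis of $\Cn$.
Write $w = a + ib$ in this basis, with $a, b \in \R^n$.
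The image of the basis has complex determinant
\[
e^{insk'} \big( 1 - sk'' \, a \cdot b + i s k'' |a|^2 \big).
\]
If $k''|a|^2 = 0$, the bracket equals one.
Otherwise it is not real for any $s > 0$, so its continuous argument stays in $(-\pi,\pi)$.
\end{proof}

We now define the barrier.
Let $c : [0,T] \to [0,\infty)$ be smooth, let $R, \alpha > 0$, and set
\[
\tau(t) := \int_0^t c(s) \, \dd s, \qquad \varrho := \frac{|z|^2}{2} + n\tau(t), \qquad \varrho_0 := \frac{R^2}{4}.
\]
The case to keep in mind is $c = 1$.
Choose smooth functions $g$ and $h$ on $[0,\infty)$, with $0 \leq g' \leq 1$ and $0 \leq h' \leq \alpha$, such that
\[
g(\varrho) = \varrho, \; h(\varrho) = 0 \;\text{ for } \varrho \leq \varrho_0, \qquad g'(\varrho) = 0, \; h'(\varrho) = \alpha \;\text{ for } \varrho \geq 2\varrho_0.
\]
Put
\begin{equation}\label{barrier}
K_t := \frac{\pi \tau(t)}{\varrho_0}\, g(\varrho) + h(\varrho),
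\end{equation}
and, for each fixed $t$, let $\psi_t$ be the time-one map of $K_t$.

\begin{prop}[Gaps of degree zero do not decrease]\label{prop:rate}
Let $\Lambda$ be a marked conical Lagrangian.
Let $\Lambda_t$ and $\Lambda'_t$ be its images under the flows of compactly supported Hamiltonians $G_t$ and $G'_t$.
Suppose that
\begin{equation}\label{subsuperR}
(G_t - c\,\theta_{\Lambda_t})(w) \geq (G'_t - c\,\theta_{\Lambda'_t})(z)
\end{equation}
for all $t \in [0,T]$, $w \in \Lambda_t \cap B_R$ and $z \in \Lambda'_t \cap B_R$.
If $\alpha$ is sufficiently large, then each point $z = \psi_t(w)$ of degree $0$ in $\psi_t(\Lambda_t) \cap \Lambda'_t$ satisfies
\begin{equation}\label{rate}
G_t(w) + \pd_t K_t(w) - G'_t(z) \geq 0.
\end{equation}
\end{prop}

\begin{proof}
The angle functions of $\Lambda_t$ and $\Lambda'_t$ are bounded uniformly in $t$, because the angle of a cone is constant along rays.
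Outside $B_R$ the map $\psi_t$ adds exactly $n\alpha$ to the angle.
So for large $\alpha$, \eqref{deg01} forces $|w| = |z| < R$.

Write $K_t = k(\rho)$.
Then $\pd_t K_t = c\,(\pi g/\varrho_0 + nk')$.
By \eqref{subsuperR} and \eqref{twistth}, the left-hand side of \eqref{rate} is at least
\[
c \left( \theta_{\Lambda_t}(w) + nk' - \theta_{\Lambda'_t}(z) + \frac{\pi g}{\varrho_0} \right)
= c \left( \theta_{\psi_t\Lambda_t}(z) - \theta_{\Lambda'_t}(z) \right) + c \left( \frac{\pi g}{\varrho_0} - \sigma \right).
\]
The first term on the right is non-negative by \eqref{deg0}.
If $\varrho \leq \varrho_0$ then $\sigma = 0$, while if $\varrho \geq \varrho_0$ then $\pi g/\varrho_0 \geq \pi > \sigma$.
So the second term is non-negative too.
\end{proof}

The slope $\alpha$ depends on the behaviour of the two families far from the origin, over which we have no control.
On any fixed ball, however, $K_t$ is eventually independent of $\alpha$, and tends to zero as $R \to \infty$.

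\section{The comparison principle}\label{SEC:comparison}

Here we use Proposition \ref{prop:rate} to compare a super-solution with a sub-solution at a point near which they stay close to each other.
Elsewhere they may be arbitrarily far apart.

Let $L_0$ be a marked Lagrangian and let $p \in L_0$.
A \emph{chart at $p$} is a symplectomorphism $\chi$ of $\Cn$, together with a radius $r > 0$, such that $\chi(0) = p$ and $\chi^{-1}(L_0) \cap B_{3r} = \R^n \cap B_{3r}$.
Charts exist: write $L_0$ near $p$ as a gradient graph over its tangent plane, and compose a unitary affine map with a map of the form $z \mapsto z + i\nabla u(x)$.
We transport markings by $\chi^{-1}$ along a fixed isotopy.
We then add the same two constants to all of the resulting markings, so that the marking of $\chi^{-1}(L_0)$ vanishes in $B_{3r}$.

\begin{thm}[Comparison principle]\label{thm:comparison}
Let $L_0$ be a marked, symplectically conical Lagrangian.
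For $t \in [0,T]$, let $L_t = \varphi_t(L_0)$ and $L'_t = \varphi'_t(L_0)$ be its images under symplectic isotopies with Hamiltonians $G$ and $G'$.
Suppose that, for some smooth $c : [0,T] \to [0,\infty)$,
\begin{equation}\label{subsuper}
\inf_{L_t} (G_t - c\,\theta_{L_t}) \geq \sup_{L'_t} (G'_t - c\,\theta_{L'_t}) \qquad \text{for all } t \in [0,T].
\end{equation}
Let $(\chi, r)$ be a chart at a point $p \in L_0$.
Suppose that, for each $t$, the marked Lagrangian $(\varphi_t \chi)^{-1}(L'_t)$ agrees in $B_{3r}$ with $\graph(\nabla f_t)$, where $f_t$ is defined for $|x| < 3r$ and satisfies
\begin{equation}\label{close}
|f_t| \leq \frac{r^2}{10}, \qquad |\nabla f_t| \leq \frac{r}{10}, \qquad \|\nabla^2 f_t\| \leq \frac{1}{10}.
\end{equation}
Then $f_T(0) \leq 0$.
\end{thm}

The proof uses the vector spaces $V(H)$ of App.~\ref{app:floer}, which are attached to a marked conical Lagrangian $\Lambda$ and an \emph{admissible} Hamiltonian $H$.
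Roughly, $V(H)$ is built from the points of degree $0$ and positive gap in the intersection of $\Lambda$ with its image under the time-one map of $H$.
We need only the properties \ref{F1}--\ref{F4} listed in Theorem \ref{thm:floer}.

By a \emph{chord} of $H$ we mean a trajectory $\gamma : [0,1] \to \Cn$ with both ends on $\Lambda$.
Its gap and degree are those of the intersection point $\gamma(1)$.
The gap is the value at $\gamma$ of the functional
\[
\gamma \mapsto \mc A(\gamma(0)) - \mc A(\gamma(1)) + \int_0^1 \big( H_s(\gamma) + \lambda(\dot\gamma) \big) \, \dd s,
\]
whose critical points are the chords.
So if $H^t$ depends smoothly on a parameter $t$, then along a smooth branch of chords the gap has derivative
\[
\mc R(t,\gamma) := \int_0^1 (\pd_t H^t_s)(\gamma(s)) \, \dd s.
\]

\begin{lem}[Propagation]\label{lem:propagate}
Let $(H^t)_{t \in [t_0,t_1]}$ be a smooth family of admissible Hamiltonians, such that $\pd_t H^t_s$ is constant in space outside a fixed compact set and $\sup |\pd_t H^t| < M$.
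Suppose that $\mc R \geq 0$ for all chords of degree $0$.
Let $\veps > 0$ and $\eta := 4M(t_1 - t_0) + 4\veps$.
Then, in $V(H^{t_0} + \eta)$, the image of $V(H^{t_0})$ is contained in the image of $V(H^{t_1} + \veps)$.
\end{lem}

\begin{proof}
Set $\Delta := M(t_1 - t_0)$ and $\veps' := \veps/(3 + t_1 - t_0)$.
By transversality, there is an arbitrarily $\mathrm{C}^\infty$--small, compactly supported perturbation $\widehat H^t$ of the family whose chords are all transverse, except at finitely many $t$.
Chords stay in a compact set, and having degree $0$ is a closed condition.
So we may arrange that $|\widehat H^t - H^t| \leq \veps'$, that $|\pd_t \widehat H^t| \leq M$, and that $\mc R \geq -\veps'$ for all chords of $\widehat H^t$ of degree $0$.

Let $\xi \neq 0$ lie in the image of $V(H^{t_0})$ in $V(H^{t_0} + \eta)$.
For $a \geq a_0 := -3\Delta - 3\veps$ we have $\widehat H^t - a \leq H^{t_0} + \eta$, so we may define
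\[
m(t) := \sup \big\{ a \geq a_0 : \xi \text{ lies in the image of } V(\widehat H^t - a) \big\}.
\]
By \ref{F1}, $m(t) \geq -\Delta - \veps'$ and $m(t_0) \geq -\veps'$.
By \ref{F3}, $m$ is finite.
The inequality $\widehat H^t \leq \widehat H^{t'} + M|t - t'|$ and \ref{F1} show that $m$ is $M$--Lipschitz; the levels needed for this all exceed $a_0$.
Moreover, $m(t)$ is the gap of a chord of $\widehat H^t$ of degree $0$, since otherwise \ref{F2} would allow us to raise $a$ beyond $m(t)$.

Away from the exceptional times, the chords lie on finitely many smooth branches, each of constant degree.
Consider a non-exceptional $t$ and a sequence $t_k \searrow t$.
After passing to a sub-sequence, $m(t_k)$ is attained on a single branch of degree $0$, which by continuity also attains $m(t)$.
Hence the lower right derivative of $m$ at $t$ is at least $-\veps'$.
It follows that $m(t_1) \geq -\veps'(1 + t_1 - t_0)$.
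Thus $\xi$ lies in the image of $V(\widehat H^{t_1} - a)$ for $a = -\veps'(2 + t_1 - t_0)$, and $\widehat H^{t_1} - a \leq H^{t_1} + \veps$.
\end{proof}

Lemma \ref{lem:propagate} carries a class forward in time without lowering its gap.
To read off information about $f$ from that class, we introduce a second twist, confined to the chart.
For $\alpha' > 1$, let $\kappa : [0,\infty) \to [0,\infty)$ be smooth and convex, with
\[
\kappa(\rho) = \rho/2 \;\text{ for } \rho \leq r^2/2, \qquad \kappa'(\rho) = \alpha' \;\text{ for } \rho \geq 2r^2.
\]
Let $\zeta$ be the time-one map of $\kappa(|z|^2/2)$.

\begin{lem}[Detection]\label{lem:detect}
Let $N$ and $N'$ be marked Lagrangians whose angle functions are bounded in modulus by $\Theta$.
Suppose that in $B_{3r}$ they agree with the graphs of $0$ and $\nabla f$ respectively, where $f$ satisfies \eqref{close}.
Let $n\alpha' > 2\Theta + (n+1)\pi$.
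Then the points of $\zeta(N) \cap N'$ of degree $-1$ have gap at most $-r^2/4$, and those of degree $0$ have gap at most $-f(0)$.
Any intersection point in $B_r$ is transverse and has degree $0$.
\end{lem}

\begin{proof}
Let $z = \zeta(w)$ be an intersection point.
If $|w| \geq 2r$, then by \eqref{deg01} and \eqref{twistth} it has neither degree $0$ nor degree $-1$.

Suppose that $r \leq |w| < 2r$.
Then $w \in \R^n$ and $z = e^{i\kappa'}w$, so $|\sin \kappa'| \, r \leq \sup|\nabla f| \leq r/10$.
As $\kappa' \geq 1/2$, this forces $\kappa' > \pi/2$.
Convexity gives $\kappa - \rho\kappa' \leq (\tfrac12 - \kappa')r^2/2$, and \eqref{graphmark} gives $|\mc A_{N'}(z)| \leq r^2/5$.
By \eqref{twistA}, the gap is at most
\[
\frac{(1 - \pi) r^2}{4} + \frac{r^2}{5} < -\frac{r^2}{4} < -f(0).
\]

Suppose finally that $|w| < r$.
In $B_r$, the marked Lagrangian $\zeta(N)$ is the gradient graph of $\tan(\tfrac12)|x|^2/2$.
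So $z$ lies over a critical point of the function $\tan(\tfrac12)|x|^2/2 - f$, whose Hessian is positive definite by \eqref{close}.
Hence $z$ is transverse and of degree $0$.
Its gap is the minimum of this function, which is at most $-f(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Apply Lemma \ref{lem:cutoff} to an isotopy from the identity to $\chi$, followed by $\varphi_t\chi$.
We obtain a smooth family $\chi_t$ of Hamiltonian diffeomorphisms, supported in a ball $B_{R_0}$ with $R_0 > 3r$, which agree with $\varphi_t\chi$ on $B_{3r}$ and transport markings there in the same way.
Let $R > R_0$ be so large that $R_0^2/2 + n\tau(T) \leq \varrho_0$ and
\begin{equation}\label{bt}
b(t) := \frac{\pi\tau(t)}{\varrho_0} \left( \frac{R_0^2}{2} + n\tau(t) \right) \leq \frac{r^2}{8} \qquad \text{for all } t \in [0,T].
\end{equation}
We shall prove that $f_T(0) \leq b(T)$.
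Since $R_0$ does not depend on $R$, the theorem then follows on letting $R \to \infty$.

Cut off $\varphi_t$ and $\varphi'_t$ at radius $R$ by Lemma \ref{lem:cutoff}.
Applying the same lemma to the symplectomorphism in Definition \ref{defn:conical} gives a marked conical Lagrangian $\Lambda$ which agrees with $L_0$ near both of the resulting sets $Q$.
Its images $\Lambda_t := \wt\varphi_t(\Lambda)$ and $\Lambda'_t := \wt\varphi'_t(\Lambda)$ agree with $L_t$ and $L'_t$ in $B_R$.
Thus \eqref{subsuperR} holds for $\wt G$ and $\wt G'$.

Choose an admissible slope $\alpha$ which is large enough for Proposition \ref{prop:rate}.
Then choose an admissible slope $\alpha' \geq \alpha + \pi\tau(T)/\varrho_0$ which is large enough for Lemma \ref{lem:detect} to apply to $\chi_t^{-1}(\Lambda_t)$ and $\chi_t^{-1}(\Lambda'_t)$ for all $t$.
Let $K_t$ be given by \eqref{barrier}, and put
\[
S_t(z) := \kappa\big( |\chi_t^{-1}(z)|^2/2 \big) + b(t).
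\]
On $\overline{B_{R_0}}$ we have $K_t \leq b(t) \leq S_t$.
Outside this ball both functions are radial, and $S_t$ has the larger slope.
Hence $0 \leq K_t \leq S_t$ on $\Cn$.

We now combine these maps into single Hamiltonians.
Take smooth $\beta_1, \beta_2, \beta_3 \geq 0$ of integral one, supported in the first, second and last thirds of $(0,1)$ respectively, and let $I_l(s) := \int_0^s \beta_l$.
Define
\[
H^t_s := t\beta_1(s)\, \wt G_{tI_1(s)} + \beta_2(s) K_t - t\beta_3(s)\, \wt G'_{t(1 - I_3(s))},
\]
and define $F^t_s$ by the same formula with $S_t$ in place of $K_t$.
Both are admissible, and $H^t \leq F^t$.
There is an $M < \infty$ which strictly bounds $\sup|\pd_t H^t|$ and $\sup|\pd_t F^t|$.

\begin{claim}\label{claim:rate}
The family $H^t$ satisfies $\mc R \geq 0$ for all chords of degree $0$.
\end{claim}

The time-one map of $H^t$ is $(\wt\varphi'_t)^{-1}\psi_t\wt\varphi_t$.
So its chords correspond, with the same gaps and degrees, to the points $z = \psi_t(w)$ of $\psi_t(\Lambda_t) \cap \Lambda'_t$.
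On the first third of a chord $\gamma$, we have
\[
(\pd_t H^t_s)(\gamma(s)) = \frac{\dd}{\dd s} \Big[ I_1(s) \, \wt G_{tI_1(s)}(\gamma(s)) \Big],
\]
because $J\nabla \wt G$ annihilates $\wt G$.
This third therefore contributes $\wt G_t(w)$ to $\mc R$, and in the same way the last third contributes $-\wt G'_t(z)$.
The middle third contributes $\pd_t K_t(w)$, as $|\gamma|$ is constant there.
Claim \ref{claim:rate} is thus Proposition \ref{prop:rate}.

\begin{claim}\label{claim:spec}
For each $t$, chords of $F^t$ of degree $-1$ have gap at most $-r^2/8$, and those of degree $0$ have gap at most $b(t) - f_t(0)$.
\end{claim}

Indeed, the time-one map of $S_t$ is $\chi_t\zeta\chi_t^{-1}$.
So the chords of $F^t$ correspond to the points of $\zeta(\chi_t^{-1}\Lambda_t) \cap \chi_t^{-1}\Lambda'_t$, with the same degrees and with gaps increased by $b(t)$.
Claim \ref{claim:spec} follows from Lemma \ref{lem:detect} and \eqref{bt}. \\

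Choose times $0 = t_0 < \dots < t_q = T$ with $4M(t_{j+1} - t_j) \leq r^2/32$.
Let $\veps > 0$ satisfy $(q+5)\veps \leq r^2/32$, and write $\veps_j := (j+1)\veps$.

\begin{claim}\label{claim:nonzero}
The map $V(H^{t_j} + \veps_j) \to V(F^{t_j} + \veps_j)$ is non-zero for each $j = 0, \dots, q$.
\end{claim}

We argue by induction.
At the initial time, $H^0 = \beta_2 K_0$ and $F^0 = \beta_2 S_0$.
The function $S_0$ vanishes only at $p \in \Lambda$, and by Lemma \ref{lem:detect} the constant chord $p$ is transverse and of degree $0$.
So the case $j = 0$ follows from \ref{F4} and Claim \ref{claim:spec}.

Suppose that the assertion holds for some $j < q$, and let $\eta := 4M(t_{j+1} - t_j) + 4\veps$.
Then $\veps_j + \eta \leq r^2/16$.
By Claim \ref{claim:spec} and \ref{F2}, the map from $V(F^{t_j} + \veps_j)$ to
\[
W := V(F^{t_j} + \veps_j + \eta)
\]
is injective.
Hence $V(H^{t_j} + \veps_j) \to W$ is non-zero.
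This map factors through $V(H^{t_j} + \veps_j + \eta)$.
So by Claim \ref{claim:rate} and Lemma \ref{lem:propagate}, applied to $H^t + \veps_j$, the map $V(H^{t_{j+1}} + \veps_{j+1}) \to W$ is also non-zero.
The latter factors through $V(F^{t_{j+1}} + \veps_{j+1})$, which proves Claim \ref{claim:nonzero}.

In particular, $V(F^T + \veps_q) \neq 0$.
By \ref{F3}, $F^T$ has a chord of degree $0$ whose gap is at least $-\veps_q$.
Claim \ref{claim:spec} then gives $f_T(0) \leq b(T) + \veps_q$, and we let $\veps \searrow 0$.
\end{proof}

\begin{rem}[An interior estimate]\label{rem:interior}
The proof uses \eqref{subsuper} only in $B_R$.
If it holds only there, and $R$ is as large as \eqref{bt} and the line before it require, then
\[
f_T(0) \leq \frac{2\pi\tau(T) \big( R_0^2 + 2n\tau(T) \big)}{R^2}.
\]
The geometry of the two families enters only through the chart.
The constant $M$, over which we have no control, affects only the number $q$ of steps.
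\end{rem}

\begin{rem}[Reflection]\label{rem:reflect}
Complex conjugation reverses the signs of $\lambda$, $\mc A$, $\theta$ and $f$.
It takes the isotopy with Hamiltonian $G(z)$ to the one with Hamiltonian $-G(\bar z)$.
It preserves symplectically conical Lagrangians and ambient LMCFs.
So each of our one-sided inequalities has a counterpart in the opposite direction.
\end{rem}

\section{Uniqueness}\label{SEC:unique}

We now deduce our main result.
The comparison principle makes the two flows agree near one point, and analyticity spreads the agreement.

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $t_\star$ be the supremum of those $t$ for which the flows agree on $[0,t]$.
Since $L_0$ is closed and $(\varphi'_t)^{-1}\varphi_t$ and its inverse are continuous in $t$, they also agree at $t_\star$.
Suppose that $t_\star < T$.
The Lagrangian $L_{t_\star}$ is symplectically conical, and both flows remain ambient when restarted from it.
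So we may assume that $t_\star = 0$.

Mark $L_0$, and normalise both Hamiltonians as in \eqref{Gtheta}.
Then \eqref{subsuper} holds with $c = 1$, both sides being zero.
Take a chart $(\chi, 2r)$ at some point of $L_0$.
The symplectomorphisms $\chi^{-1}\varphi_t^{-1}\varphi'_t\chi$ and their inverses converge locally smoothly to the identity as $t \searrow 0$.
Hence there is a $T_1 \in (0,T)$ such that, for $t \leq T_1$, the marked Lagrangian $(\varphi_t\chi)^{-1}(L'_t)$ agrees in $B_{4r}$ with the graph of $\nabla f_t$, where $f_t$ satisfies \eqref{close} for $|x| < 4r$.

For $x_0 \in \R^n$ with $|x_0| < r$, the pair $(\chi(\,\cdot + x_0), r)$ is also a chart, and in it $f_t$ is replaced by $f_t(\,\cdot + x_0)$.
Theorem \ref{thm:comparison}, applied on $[0,t]$, gives $f_t(x_0) \leq 0$.
Remark \ref{rem:reflect} gives $f_t(x_0) \geq 0$.
Thus $L_t$ and $L'_t$ share a non-empty open subset for each $t \leq T_1$.

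Near any point of space-time, an LMCF is the gradient graph of a smooth solution to \eqref{potential} over a tangent plane.
Smooth solutions of an analytic parabolic equation are real-analytic in space at interior times (\cite{Fri}).
So for $0 < t \leq T_1$, the sets $L_t$ and $L'_t$ are closed, connected, real-analytic submanifolds of the same dimension with an open subset in common.
They therefore coincide, which contradicts $t_\star = 0$.
\end{proof}

\section{Angle bounds and the Harnack inequality}\label{SEC:bounds}

To prove Theorem \ref{thm:bounds}, we compare a flow with its own time-translates and parabolic rescalings.
By Remark \ref{rem:reflect}, only the upper bounds need proof.
By continuity, it suffices to prove them at a point $\varphi_{T_1}(p)$ with $p \in L_0$ and $0 < T_1 < T$.
Fix a chart $(\chi, 2r)$ at $p$, and normalise $G$ as in \eqref{Gtheta}.

In both proofs, we apply Theorem \ref{thm:comparison} in the chart $(\chi, r)$ to a pair of isotopies which runs in two stages.
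We reparametrise each stage to be stationary near the junction.
This multiplies $G$, $G'$ and $c$ by the same non-negative function of time, and so preserves \eqref{subsuper}.
The pair depends smoothly on a parameter, at one value of which the two isotopies and their Hamiltonians coincide.
For nearby values, the graphical hypothesis and \eqref{close} hold throughout both stages, as in \S\ref{SEC:unique}.

\begin{proof}[Proof of \eqref{anglebdd}]
We may assume that $\Theta := \sup_{L_0}\theta$ is finite.
Let $\delta > 0$ be small.

In the first stage, which lasts for time $\delta$, the first family is the static $L_0$ with the constant Hamiltonian $\Theta$, and the second is the given flow.
Then \eqref{subsuper} holds with $c = 1$, because $\Theta - \theta \geq 0$ on $L_0$.
In the second stage, for $t \in [0,T_1]$, the two families are $L_t$ and $L_{t+\delta}$.
Now \eqref{subsuper} holds with $c = 1$ and equality.

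Let $u^\delta$ be the function whose gradient graph is $(\varphi_{T_1}\chi)^{-1}(L_{T_1+\delta})$ in $B_{3r}$, with markings transported by $G$.
The constant Hamiltonian of the first stage lowers the final $f$ by $\delta\Theta$.
So Theorem \ref{thm:comparison} gives
\[
u^\delta(0) \leq \delta\Theta.
\]
But $u^0 = 0$, and $\pd_\delta u^\delta(0)$ at $\delta = 0$ is the speed of the family $L_{T_1+\delta}$ at $\varphi_{T_1}(p)$.
This speed is $\theta$, and hence $\theta \leq \Theta$ there.
\end{proof}

\begin{proof}[Proof of \eqref{harnack}]
We may assume that $\Theta := \sup_{L_0}\mc A$ is finite.
For $\nu > 0$, mark the dilation $\nu L$ of a marked Lagrangian $L$ by $(\nu^2\mc A, \theta)$.
Since $\lambda$ vanishes on radial vectors, the family $\nu \mapsto \nu L$ has speed $2\nu\mc A$.

We first check that $(\nu L_0)_{\nu \in [1,2]}$ is carried by a symplectic isotopy.
Write $L_0 = \Phi(\Lambda)$ with $\Lambda$ conical.
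Outside a compact set, the family $\nu\Lambda$ is stationary and its speed is locally constant.
Its speed therefore extends to a Hamiltonian with bounded gradient, whose flow $\Xi_\nu$ is complete and takes $\Lambda$ to $\nu\Lambda$.
With $\Phi^\nu := \nu\Phi(\,\cdot\,/\nu)$, the isotopy $\Phi^\nu \Xi_\nu \Phi^{-1}$ takes $L_0$ to $\nu L_0$.
As $L_0$ is connected, we may normalise its Hamiltonian to equal the speed of $\nu L_0$.

Now fix $\nu > 1$ close to one.
In the first stage, for $s \in [1,\nu]$, the first family is the static $L_0$ with the constant Hamiltonian $2s\Theta$, and the second is $sL_0$.
Then \eqref{subsuper} holds with $c = 0$.
In the second stage, for $t \in [0,T_1]$, the two families are the ambient LMCFs $L_t$ and $\nu L_{t/\nu^2}$.
Now \eqref{subsuper} holds with $c = 1$ and equality.

Let $u^\nu$ be the function whose gradient graph is $(\varphi_{T_1}\chi)^{-1}(\nu L_{T_1/\nu^2})$ in $B_{3r}$.
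As before, Theorem \ref{thm:comparison} gives
\[
u^\nu(0) \leq (\nu^2 - 1)\Theta,
\]
and $u^1 = 0$.
By \eqref{speed} and \eqref{Aevol}, the family $\nu \mapsto \nu L_{T_1/\nu^2}$ has speed $2\mc A - 2T_1\theta$ at $\nu = 1$.
Differentiating there gives $\mc A - T_1\theta \leq \Theta$ at $\varphi_{T_1}(p)$.
\end{proof}

\noindent{\it With this, Theorem \ref{thm:bounds} is established.}

\section{Towards a wider class of flows}\label{SEC:beyond}

The isotopies in Definition \ref{defn:ambient} allow us to replace a flow, on an arbitrarily large ball, by a compactly supported deformation of a conical Lagrangian, for which Floer cohomology is defined.
Uniform properness alone does not obviously permit such a replacement.
We do not know whether Theorem \ref{thm:unique} holds for all uniformly proper LMCFs when $n \geq 2$.
Our argument also leaves open the cases of non-exact initial data, of flows which cease to be embedded, and of competitors which solve the MCF but are not Lagrangian.

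\appendix

\section{Filtered Floer cohomology}\label{app:floer}

We state the facts from Floer theory which were used in \S\ref{SEC:comparison}.
They belong to the standard construction of wrapped Floer cohomology, with coefficients in $\mathbb{Z}/2$.
See \cite{Flo} for the complex, \cite{Sei} for the grading, \cite{AS, Rit} for conical ends and continuation maps, and \cite{Gong} for the action filtration.

Fix a marked conical Lagrangian $\Lambda \subset \Cn$.
A slope $\alpha$ is \emph{admissible} if $e^{i\alpha}\Lambda \cap \Lambda$ is compact; by Sard's theorem, almost every slope is.
A smooth Hamiltonian $(H_s)_{s \in [0,1]}$ is \emph{admissible} if, outside a compact set,
\[
H_s = a(s)\frac{|z|^2}{2} + b(s),
\]
where $\int_0^1 a$ is an admissible slope.
Let $\Spec_j(H)$ be the set of gaps of chords of $H$ of degree $j$.
It is compact, and adding a constant to $H$ translates it by that constant.

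\begin{thm}[Filtered Floer cohomology in degree zero]\label{thm:floer}
To each admissible $H$ there is associated a vector space $V(H)$, with the following properties.
\begin{enumerate}
\renewcommand{\theenumi}{(F\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item\label{F1} If $H \leq H'$ pointwise, there is a linear map $V(H) \to V(H')$.
These maps are compatible with composition.
\item\label{F2} Let $a \leq a'$.
The map $V(H - a') \to V(H - a)$ is surjective if $[a,a']$ is disjoint from $\Spec_0(H)$, and injective if $[a,a']$ is disjoint from $\Spec_{-1}(H)$.
\item\label{F3} If $\Spec_0(H) \subset (-\infty,a)$, then $V(H - a) = 0$.
\item\label{F4} Let $H = \beta(s)K$ and $F = \beta(s)S$ be admissible, where $\beta \geq 0$ has integral one and $0 \leq K \leq S$.
Suppose that $S$ vanishes only at a point $p \in \Lambda$, and that the constant chord $p$ of $F$ is transverse and of degree $0$.
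If $\veps > 0$ and $\Spec_{-1}(F) \subset (-\infty,-\veps)$, then the map $V(H + \veps) \to V(F + \veps)$ is non-zero.
\end{enumerate}
\end{thm}

\begin{proof}[Derivation from the cited construction]
Suppose first that all chords of $H$ are transverse.
They then generate the Floer cochain complex, whose differential raises the degree by one and increases the gap.
Chords of positive gap span a sub-complex, and we take its cohomology in degree $0$.
A monotone homotopy from $H$ to $H' \geq H$ induces a continuation map which does not decrease the gap.
On the cohomology of these sub-complexes, the map is independent of the homotopy and compatible with composition.

For a general $H$, define $V(H)$ as the direct limit of these groups over transverse $H'$ with $\sup(H' - H) < 0$.
This gives \ref{F1}.
The limit may be taken over $\mathrm{C}^\infty$--small perturbations of $H$, for which each $\Spec_j$ lies in a small neighbourhood of $\Spec_j(H)$.
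Property \ref{F3} follows, as there are then no generators.
Property \ref{F2} follows from the long exact sequence whose third term is generated by the chords with gaps in $(a,a']$.

For \ref{F4}, recall the unit cocycle (\cite{Rit}; cf.~\cite{Alb}).
It counts solutions $v$ of Floer's equation on a strip with boundary on $\Lambda$, in which the Hamiltonian is multiplied by a non-decreasing cut-off function $\vartheta$, and which converge at the output end to a chord of degree $0$.
If $H$ is the Hamiltonian, the energy of such a solution equals the gap of the output minus $\iint \vartheta' H(v)$.
So for $H \geq 0$ the unit defines a class in $V(H + \veps)$, and these classes are preserved by the maps in \ref{F1}.

It remains to see that the class is non-zero for $F$.
Make $F$ transverse by a small perturbation, supported away from $p$, which keeps it non-negative.
The chord $p$ has gap zero.
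A solution with output $p$ thus has zero energy, and is constant.
The same identity, applied to the non-negative quadratic part of $F$ at $p$, shows that the linearised operator at the constant solution is injective.
Its index is zero, so the solution is regular, and $p$ occurs in the unit cocycle with coefficient one.
There are no generators of degree $-1$ with gap at least $-\veps$, so this cocycle is not a coboundary.
\end{proof}

\end{document}
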